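\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\re}{Re}

\title[Instanton corrections on Calabi-Yau hypersurfaces]{Instanton corrections and wall-crossing for the Ricci-flat metric on Calabi-Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

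\begin{abstract}
The SYZ picture predicts that a maximally degenerating Calabi-Yau metric is semi-flat up to instanton corrections, which are exponentially small and are carried by walls issuing from the discriminant. We detect these corrections in the Ricci-flat metric of general and Fermat hypersurfaces in projective space, in every dimension $n\geq 2$. Over any small ball in the smooth part of the base, the distance from the metric to the semi-flat metrics lies between two powers of the degeneration parameter. Near a general point of the discriminant we compute the exponent along the walls, and show that it is strictly larger off the walls.

The proof combines Agmon estimates on the collapsing tori with an analysis of the real Monge-Amp\`ere metric at the discriminant.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a polarized maximal degeneration $X\to\D^*$ of Calabi-Yau $n$-folds. Put $\eps=\lvert\log\lvert t\rvert\rvert^{-1}$, and let $\omega_t$ be the Ricci-flat K\"ahler form on $X_t$, rescaled by $\eps$. Strominger, Yau and Zaslow \cite{SYZ} make two predictions about $\omega_t$. The first is that, away from a discriminant $\Gamma$ in an $n$-dimensional base, $\omega_t$ is asymptotically \emph{semi-flat}, that is, invariant under a local action of a compact $n$-torus. The second is that this symmetry is broken by \emph{instanton corrections} of size $e^{-A/\eps}=\lvert t\rvert^{A}$, where $A$ is the area of a disc in the mirror. The second prediction is the one that links the metric to enumerative geometry. In the form given to it by Fukaya \cite{Fu}, the corrections are Fourier modes along the tori, concentrated on walls swept out by gradient lines that start on $\Gamma$. Its algebraic counterpart is the wall-crossing of \cite{KS}, \cite{GS}.

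The first prediction is now a theorem on a region of almost full volume. Li proved it for the Fermat family \cite{Li22}, and reduced the general case to a property of the non-archimedean Calabi-Yau metric \cite{Li23}. That property was obtained for hypersurfaces by Pille-Schneider \cite{PS} and by Hultgren-Jonsson-Mazzon-McCleerey \cite{HJMM}, and in general by Li \cite{Li26}, using the valuatively independent bases of Blum-Liu \cite{BL}. The error in these theorems is $o(1)$, so they do not see instantons.

Results on the second prediction mostly concern hyperk\"ahler metrics. Gross-Wilson \cite{GW} proved exponential closeness for elliptic K3 surfaces by gluing in the Ooguri-Vafa metric \cite{OV}. There is a twistorial description of the corrections \cite{GMN}, \cite{KTZ}, and there are decay estimates on Hitchin moduli spaces, see for instance \cite{DN}, \cite{Fr}. Outside this setting, Chan-Leung-Ma \cite{CLM} recover scattering diagrams from a Maurer-Cartan equation with prescribed initial walls, and Li \cite{LiOV} constructs non-compact models in dimension three. We know of no earlier result that determines the size of a correction on a compact Calabi-Yau manifold with holonomy $SU(n)$, $n\ge3$. That is the purpose of this paper.

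For a small open set $U$ of the base, let $\dev_t(U)$ be the $\mathcal C^1$-distance over $U$ from $\omega_t$ to the set of semi-flat forms. The torus action is allowed to vary (definition \ref{def dev}), so a lower bound for $\dev_t(U)$ cannot be an artifact of the coordinates. We start with a general upper bound, which follows rather directly from \cite{Li26}.

\begin{thmA}
Let $X\to\D^*$ be a polarized maximal degeneration of Calabi-Yau manifolds, defined over an algebraic curve. Every point in an open subset of full measure of the essential skeleton has a neighbourhood $U$ with the following property. There are $a>0$ and semi-flat Ricci-flat K\"ahler forms $\omega_t^{\rm sf}$ over $U$ such that
$$\lVert\omega_t-\omega_t^{\rm sf}\rVert_{\mathcal C^r}=O(\lvert t\rvert^a)\quad\text{for all }r.$$
\end{thmA}

Our main results concern the degenerations studied in \cite{PS}:
\begin{equation}\tag{$*$}\label{hyp}
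X=\{z_0\cdots z_{n+1}+tF=0\}\subset\mathbb P^{n+1}\times\D^*,\qquad n\geq2 .
\end{equation}
Either $F$ is a general form of degree $n+2$, and we put $k=1$, or $F=\sum z_i^{n+2}$, and we put $k=n+2$. The essential skeleton is
$$B=\Big\{\xi\in\R^{n+2}\ \Big|\ \sum\xi_i=1,\ \min\xi_i=0\Big\},$$
where $\xi_i$ is the limit of $-\eps\log(\lvert z_i\rvert/\max_l\lvert z_l\rvert)$. The discriminant $\Gamma$ is the set where the minimum and the maximum of the $\xi_i$ are each attained at least twice. The next theorem says that instanton corrections are present everywhere.

\begin{thmB}
Let $X$ be as in \eqref{hyp}. For every ball $U$ that is relatively compact in an affine chart of $B\setminus\Gamma$, there are $0<a<A<\infty$ such that
$$\lvert t\rvert^{A}\leq\dev_t(U)\leq\lvert t\rvert^{a}\qquad\text{for }\lvert t\rvert\ll1 .$$
Moreover, $A$ can be chosen so that, for $\lvert t\rvert\ll1$, every holomorphic vector field $V$ over $U$ with $\frac12\le\lvert V\rvert\le 2$ satisfies $\sup\lvert\Lie_{V+\bar V}\,\omega_t\rvert\geq\lvert t\rvert^A$.
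\end{thmB}

Thus the torus symmetry holds to all orders in $\eps$, and every one of its directions is broken at a finite order in $t$. Near $\Gamma$ we can say what this order is. Up to a permutation, a general point $p\in\Gamma$ satisfies
\begin{equation}\tag{$**$}\label{gen}
0=\xi_0=\xi_1<\xi_l<\xi_n=\xi_{n+1}\qquad(2\le l\le n-1).
\end{equation}
Two facets meet at $p$. They play symmetric roles, so we look at $\{\xi_0=0\}$. There the \emph{wall} is the hyperplane $\{\xi_n=\xi_{n+1}\}$. It is a union of gradient lines of $\xi_1$ for the limit metric, and $k\xi_1$ is the area of the corresponding tropical disc. Let $c\neq0$ be the ratio of the coefficients of $z_0^{n+2-k}z_1^k$ and $z_0^{n+2}$ in $F$.

\begin{thmC}
Let $X$ be as in \eqref{hyp} and $p$ as in \eqref{gen}. Let $x$ be a point of the open facet $\{\xi_0=0\}$ that is close enough to $p$.
\begin{enumerate}
\item If $x$ is on the wall, then for every $\eta>0$ and every small enough neighbourhood $U$ of $x$,
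$$\lvert t\rvert^{k\xi_1(x)}\leq\dev_t(U)\leq\lvert t\rvert^{k\xi_1(x)-\eta}\qquad\text{for }\lvert t\rvert\ll1 .$$
\item If $x$ is not on the wall, there are $\sigma>0$ and a neighbourhood $U$ of $x$ such that $\dev_t(U)=O(\lvert t\rvert^{k\xi_1(x)+\sigma})$.
\item In case (2), use the coordinates $z_1/z_0,\dots,z_n/z_0$. Let $\phi_t$ be the K\"ahler potential, $\bar\phi_t$ its average over the tori and $u(\xi_1,\dots,\xi_n)$ its limit. Up to $O(\lvert t\rvert^{k\xi_1(x)+\sigma})$, we have over $U$
$$\phi_t-\bar\phi_t=\begin{cases}0&\text{if }\xi_n<\xi_{n+1},\\[2pt]
\eps\big(\frac{\partial u}{\partial\xi_n}+o(1)\big)\re\big(c\,(z_1/z_0)^k\big)&\text{if }\xi_n>\xi_{n+1}.\end{cases}$$
\end{enumerate}
\end{thmC}

So the Ricci-flat metric determines the position of the wall and the area of the disc. The lower bounds are proved only for the families \eqref{hyp}. Theorem C concerns only the leading correction near $\Gamma$. We do not compute its profile inside the wall, and we do not treat the scattering of walls.

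Here is the idea of the proof. A Fourier mode $m$ decays at a rate given by the length of the covector $m$ in the limit metric. We show that near $p$ the shortest mode is the one fixed by the monodromy and normal to the face containing $p$. This gives sharp decay estimates in the two charts adjacent to the wall. The charts differ by a wall-crossing transformation, which is larger than the error on either side, so no torus action can fit both sides. Finally, an approximate symmetry can be continued analytically, as in Nomizu's theorem on Killing fields \cite{No}. This carries the lower bound from the wall to the rest of the base.

\medskip\noindent\textbf{Notation and conventions.} We write $R=\eps^{-1}$, so that $\lvert t\rvert=e^{-R}$. A fixed positive factor in $\omega_t$ plays no role and is ignored. Constants never depend on $t$. An estimate holds \emph{with all derivatives} if it holds in each $\mathcal C^r$-norm, with a constant depending on $r$.

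\medskip\noindent\textbf{Organization of the paper.} Section \ref{sec charts} introduces the local setting. Section \ref{sec decay} contains the decay estimate and the proof of theorem A. Section \ref{sec hyp} studies the limit metric of the hypersurfaces near the discriminant. Theorem C is proved in section \ref{sec wall}, and theorem B in section \ref{sec prop}.

\section{The semi-flat region}\label{sec charts}

\subsection{Collapsing charts}
For $U\subset\R^n$ open, the \emph{tube} over $U$ is
$$T_t(U)=\{\zeta=x+i\theta\in\C^n/2\pi i\eps\Z^n\mid x\in U\}.$$
Its monomials are $z^m=e^{-R\langle m,\zeta\rangle}$ for $m\in\Z^n$. All derivatives and norms on tubes are taken in the coordinates $\zeta$. Integrals use $dx$ times the Haar probability measure in $\theta$. A bar over a real function denotes its average in $\theta$.

We will often use the following consequence of the Cauchy inequalities for Laurent coefficients. If $U'\Subset U$ are balls and $h_t$ are uniformly bounded holomorphic functions on $T_t(U)$, then $h_t$ differs from its constant term by $O(\lvert t\rvert^\kappa)$ on $T_t(U')$, with all derivatives. Here $\kappa>0$ depends only on $U$ and $U'$.

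\begin{defn}\label{def chart}
A \emph{collapsing chart} over an open set $D\subset\R^n$ consists of the following data. First, a smooth function $u$ on $D$ whose Hessian is positive and has constant determinant. Second, for $D'\Subset D$ and $\lvert t\rvert$ small, compatible open embeddings $T_t(D')\subset X_t$ and potentials $\phi_t$ on $T_t(D')$ with $\omega_t=i\ddbar\phi_t$. We require that on $T_t(D')$:
\begin{enumerate}
\item $\phi_t-u(x)\to0$ with all derivatives;
\item $\det(\partial_j\partial_{\bar l}\phi_t)=\lvert f_t\rvert^2$, where $f_t$ is holomorphic and $f_t=c_t+O(\lvert t\rvert^\gamma)$ for constants $c_t$ and some $\gamma>0$.
\end{enumerate}
\end{defn}

We write $g=\sum u_{jl}\,dx_jdx_l$ for the Hessian metric on $D$. Gradients and lengths on $D$ refer to $g$.

\begin{theo}[{\cite{Li23}, \cite{Li26}, \cite{BL}}]\label{thm Li}
Let $X$ be as in theorem A. After a finite base change, an open subset of full measure of $\Sk(X)$ is covered by collapsing charts.
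\end{theo}

The coordinates are the logarithms of local equations of the components through a zero-dimensional stratum of a semistable model. Property (1) is the smooth convergence on the generic region. Property (2) holds because the holomorphic volume form is a unit times the logarithmic volume form at that stratum.

\subsection{The distance to semi-flat forms}

\begin{defn}\label{def dev}
Let $U\Subset D$. A smooth $(1,1)$-form $\omega'$ on $T_t(U)$ is \emph{semi-flat} if $\Lie_{V_j+\bar V_j}\omega'=0$ for some holomorphic vector fields $V_1,\dots,V_n$ whose matrix in the frame $(i\,\partial/\partial\zeta_l)$ is everywhere within $\frac12$ of the identity in operator norm. We set
$$\dev_t(U)=\inf\big\{\lVert\omega_t-\omega'\rVert_{\mathcal C^1(T_t(U))}\ \big|\ \omega'\text{ semi-flat}\big\}.$$
\end{defn}

The class is deliberately large. Suppose that $w_j=z_je^{h_j}$, where the $h_j$ are holomorphic and uniformly bounded on a slightly larger tube. Then every form $i\ddbar\, v(\eps\log\lvert w_1\rvert,\dots,\eps\log\lvert w_n\rvert)$ is semi-flat for small $t$.

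If $U'\Subset U$, the Cauchy inequalities give, for $\omega'$ and $V_j$ as in the definition,
\begin{equation}\label{eq Lie dev}
\sup_{T_t(U')}\lvert\Lie_{V_j+\bar V_j}\omega_t\rvert\le C\lVert\omega_t-\omega'\rVert_{\mathcal C^1(T_t(U))}.
\end{equation}

\section{Decay of the Fourier modes}\label{sec decay}

Fix a collapsing chart over $D$ for which one exponent $\gamma$ works for all $D'\Subset D$. Let $\Lambda\subset\Z^n$ be a subgroup of finite index containing all the Fourier modes of the $\phi_t$, and put
$$\mu(x)=\min\{\lvert m\rvert_{g(x)}\mid m\in\Lambda\setminus0\},$$
where $m$ is viewed as a covector. The following estimate is of Agmon type \cite{Ag}.

\begin{prop}\label{prop agmon}
Let $a:D\to[0,\gamma]$ be locally Lipschitz, with $\lvert\nabla a\rvert\le\mu$ almost everywhere. Assume that $\{a\ge\delta\}$ is compact for every $\delta>0$. Then for every $\eta>0$,
$$\phi_t-\bar\phi_t=O(\lvert t\rvert^{a(x)-\eta})$$
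with all derivatives, locally uniformly over $D$.
\end{prop}

\begin{proof}
Put $w=\phi_t-\bar\phi_t$. Let $(A^{j\bar l})$ be the mean over $\tau\in[0,1]$ of the cofactor matrices of the complex Hessians of $\bar\phi_t+\tau w$. This matrix is Hermitian and divergence free. It converges locally uniformly to a constant positive multiple of $(u^{jl})$. We have
\begin{equation}\label{eq lin}
A^{j\bar l}w_{j\bar l}=\lvert c_t\rvert^2-\det(\partial_j\partial_{\bar l}\bar\phi_t)+O(\lvert t\rvert^\gamma).
\end{equation}

Fix $\delta\in(0,1)$ and put $b=(1-\delta)(a-\delta)_+$. Let $\chi\in\mathcal C^\infty_c(D)$ take values in $[0,1]$ and be equal to $1$ near the support of $b$ and near a given compact set. Put $\varrho=\chi e^{Rb}$. Integration by parts gives
\begin{equation}\label{eq ibp}
\int A^{j\bar l}(\varrho w)_j(\varrho w)_{\bar l}=\int A^{j\bar l}\varrho_j\varrho_{\bar l}\,w^2-\int\varrho^2w\,A^{j\bar l}w_{j\bar l}.
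\end{equation}
The first two terms on the right of \eqref{eq lin} do not depend on $\theta$, and $\varrho^2w$ has mean zero on each torus. Since $\varrho\lvert t\rvert^\gamma\le1$, the last integral in \eqref{eq ibp} is $O(\lVert\varrho w\rVert_{L^2})$.

For a real function $h$ we have $4u^{jl}h_jh_{\bar l}=\lvert d_xh\rvert_g^2+\lvert d_\theta h\rvert_g^2$. The modes of $\varrho w$ lie in $\Lambda\setminus0$, so
$$\int\lvert d_\theta(\varrho w)\rvert_g^2\geq R^2\int\mu^2\varrho^2w^2 .$$
On the other hand, $\lvert\nabla\varrho\rvert\le(1-\delta)R\mu\varrho$ where $d\chi=0$. Where $d\chi\ne0$, both $\nabla\varrho$ and $w$ are bounded. Hence \eqref{eq ibp} gives
$$\big(1-(1-\delta)^2-o(1)\big)R^2\int\mu^2\varrho^2w^2\le C+C\lVert\varrho w\rVert_{L^2},$$
and $\lVert\varrho w\rVert_{L^2}$ is bounded.

Lift $w$ to $\C^n$. By periodicity, on a ball of small fixed radius centred above $x$ we get $\lVert w\rVert_{L^2}=O(\lvert t\rvert^{b(x)-\delta})$. All derivatives of $w$ are bounded on that ball. Interpolating with a derivative of high order gives $\lVert w\rVert_{\mathcal C^r}\le C\lVert w\rVert_{L^2}^{1-\delta}$. The result follows by taking $\delta$ small.
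\end{proof}

\begin{proof}[Proof of theorem A]
Take a point in a collapsing chart, and shrink the chart so that $\gamma$ is uniform. Apply proposition \ref{prop agmon} with $\Lambda=\Z^n$ to a small multiple of a bump function. Over a neighbourhood of a closed ball $\bar U$ we obtain $\phi_t-\bar\phi_t=O(\lvert t\rvert^a)$ with all derivatives, for a constant $a>0$. After decreasing $a$, it follows that $\det D^2\bar\phi_t=4^n\lvert c_t\rvert^2+O(\lvert t\rvert^a)$ with all derivatives.

Since $\bar\phi_t\to u$, the inverse function theorem and Schauder estimates give a convex solution of
$$\det D^2u_t=4^n\lvert c_t\rvert^2\ \text{ in }U,\qquad u_t=\bar\phi_t\ \text{ on }\partial U,$$
such that $u_t-\bar\phi_t=O(\lvert t\rvert^a)$ with all derivatives. We take $\omega_t^{\rm sf}=i\ddbar u_t(x)$ and conclude by theorem \ref{thm Li}.
\end{proof}

\section{Degenerations of hypersurfaces}\label{sec hyp}

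From now on $X$ is as in \eqref{hyp}. By a general $F$ we mean one that cuts each toric stratum in a smooth divisor and contains all the monomials $z_i^{n+2}$ and $z_i^{n+1}z_j$.

\subsection{The charts}
Let $\tau_i=\{\xi_i=0\}$ be the facets of $B$, and let $B_j\subset B$ be the set where $\xi_j$ is strictly larger than the other coordinates. The open facets $\tau_i^\circ$ and the $B_j$ cover $B\setminus\Gamma$.

Fix $j$ and $l\neq j$. The functions $x_i=\xi_i-\xi_l$, for $i\ne j,l$, embed $B\setminus\tau_j$ in $\R^n$. Their restrictions to
$$B_j'=B_j\cup\bigcup_{i\ne j}\tau_i^\circ$$
are integral affine coordinates on $B\setminus\Gamma$. Let $\xi$ vary in a compact subset of $B\setminus\tau_j$. Take $\lvert z_i\rvert=\lvert t\rvert^{\xi_i}$ for $i\neq j$, and put $\Pi=\prod_{i\ne j}z_i$. The equation of $X_t$ reads
$$z_j=-(t/\Pi)\,F(z),\qquad\text{where }\lvert t/\Pi\rvert=\lvert t\rvert^{\xi_j}.$$
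For small $t$ it has exactly one solution with $\lvert z_j\rvert\le1$. So $z_i/z_l=e^{-R\zeta_i}$ defines an embedding of the tube in $X_t$, which we call the \emph{$j$-th chart}. In it, the holomorphic volume form is a constant multiple of
\begin{equation}\label{eq vol}
\big(1+t\,\partial_jF/\Pi\big)^{-1}\bigwedge d\zeta_i=\big(1+O(\lvert t\rvert^{\xi_j})\big)\bigwedge d\zeta_i .
\end{equation}
Over a compact subset of an open facet, two charts differ by an integral affine transformation, a translation with real part $O(\eps)$, and a holomorphic term $O(\lvert t\rvert^\kappa)$.

Let $\lVert\cdot\rVert_t$ be the Hermitian metric on $\mathcal O_{X_t}(1)$ with Ricci-flat curvature. We use the potential $\phi_t=-\eps\log\lVert z_l\rVert_t$. We need the following known results.

\begin{theo}\label{thm known}
For a suitable normalization of $\lVert\cdot\rVert_t$, there is a continuous $\mathfrak S_{n+2}$-invariant function $\psi$ on $B$ with the following properties.
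\begin{enumerate}
\item The $j$-th chart is a collapsing chart over $B_j'$, with $u=\psi+\xi_l$ and $\det D^2u=1$.
\item On each closed facet, $\psi$ is $\mathcal C^1$ and strictly convex, and its differential is a homeomorphism onto a convex polytope.
\end{enumerate}
\end{theo}

Here $\psi$ is the potential of the non-archimedean Calabi-Yau metric. It is symmetric, and it solves the real Monge-Amp\`ere equation on $B\setminus\Gamma$, by \cite{Li22}, \cite{PS}, \cite{HJMM}. Assertion (2) and the smoothness on $B\setminus\Gamma$ come from \cite{AHJMM}. Indeed, by symmetry $d\psi$ is the optimal transport map from $\tau_0\subset\R^{n+1}$ to the convex polytope
$$\{y\in\R^{n+1}/\R\mathbf 1\mid\langle y,\mathbf 1+e_i-(n+2)e_j\rangle\geq-1\ \text{for all }i,j\},$$
so Caffarelli's theorem \cite{Caf} applies to it and to its inverse.

For the Fermat family, the convergence in (1) is proved in \cite{Li22}, and \cite[\S5.1]{PS} shows that no subsequence is needed. For general $F$, the Calabi-Yau potentials converge uniformly in the hybrid topology to the non-archimedean one \cite{Li25}. The latter factors through the retraction onto $B$ over $B\setminus\Gamma$ \cite[\S5.2]{PS}, so $\phi_t\to u$ uniformly on tubes. Savin's theorem \cite{Sa} then gives smooth convergence, as in \cite{Li22}.

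For general $F$ we take $\Lambda=\Z^n$. For the Fermat family, $\phi_t$ is invariant under the diagonal matrices of determinant one whose entries are $(n+2)$-th roots of unity, and we let $\Lambda$ consist of the invariant monomials. In both cases, in a chart with $j\geq2$,
\begin{equation}\label{eq lattice}
(z_1/z_0)^e\in\Lambda\iff k\mid e .
\end{equation}

\subsection{The limit metric near the discriminant}
Fix $p$ as in \eqref{gen}, and take $l=0$. Near $p$, the set $B\setminus\Gamma$ is covered by $B'_n$ and $B'_{n+1}$. Put
$$s=\xi_1-\xi_0 .$$
This function is affine in both charts. It is positive on $\tau_0^\circ$ and negative on $\tau_1^\circ$.

For $2\le i\le n$, let $\partial_i$ be the vector field that increases $\xi_i$ and decreases $\xi_{n+1}$ at unit speed. These fields are constant in both charts, and they form a basis of the integral vectors killed by $ds$. Put
$$y_i=\partial_iu,\qquad y=(y_2,\dots,y_n),\qquad H'=(\partial_i\partial_ju)_{2\le i,j\le n},\qquad\lambda=\lvert\nabla s\rvert^2 .$$
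Then
\begin{equation}\label{eq cometric}
\langle\nabla s,\nabla y_i\rangle=0,\qquad\langle\nabla y_i,\nabla y_j\rangle=H'_{ij},\qquad\lambda=\det H' .
\end{equation}
By theorem \ref{thm known}(2), $(s,y)$ is continuous and injective near $p$. It is therefore a system of topological coordinates, smooth off $\Gamma$. By symmetry and strict convexity, $y_n$ has the sign of $\xi_n-\xi_{n+1}$. So $\Gamma$ is the zero set of
$$\rho=(s^2+y_n^2)^{1/2}.$$

We recall three facts about the Hessian metric of a solution of $\det D^2u=1$. Its Laplacian is $u^{jl}\partial_j\partial_l$, so affine functions and first derivatives of $u$ are harmonic. Its Ricci curvature is non-negative \cite{Cal}. If the geodesic ball of radius $r$ about $x$ is relatively compact, then $\lvert D^3u\rvert_g(x)\le C_n/r$ \cite{Cal}.

\begin{lem}\label{lem pog}
The matrix $H'$ is bounded near $p$.
\end{lem}

This is Pogorelov's estimate at a flat piece of the boundary. Similar estimates appear in \cite{JS} and \cite{CT}.

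\begin{proof}
By symmetry it suffices to work on $\tau_0$. Let $Q=du(\tau_0)$, and let $q_0$ be an interior point of $Q$. For small $\kappa>0$ put
$$q=(1-\kappa)du(p)+\kappa q_0,\qquad\ell(x)=u(p)+\kappa+\langle q,x-p\rangle .$$
By strict convexity, for $\kappa$ small the set $\{\ell\geq u\}\subset\tau_0$ lies in a neighbourhood of $p$ in which $\tau_0$ is the half-space $\{s\geq0\}$.

Approximate $\tau_0$ from inside by smooth convex domains that agree with it in this neighbourhood, and $Q$ by smooth convex domains $\tilde Q$. Let $\tilde u$ be the potentials of the optimal maps between the uniform probability measures. They are smooth up to the boundary, by \cite{CLW} and Schauder theory. They are uniformly Lipschitz, and by uniqueness of the optimal map they converge uniformly to $u$ after adding constants. Fix $v=\partial_i$, and consider on $\{\ell>\tilde u\}$ the function
$$P=\log(\ell-\tilde u)+\log\tilde u_{vv}+\tfrac12(\tilde u-\ell)_v^2 .$$
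It attains its maximum. We claim that it does not do so on $\{s=0\}$.

Let $G$ be a concave defining function of $\tilde Q$, positive inside. On $\{s=0\}$ we have $G(d\tilde u)=0$. Put $\beta=dG(d\tilde u)$, which is a tangent vector to $\R^n$. The covector $D^2\tilde u(\beta,\cdot)$ is a positive multiple of $ds$, so $\beta$ points into the half-space. Differentiating the boundary condition once and twice along $v$ gives $\tilde u_{v\beta}=0$ and $\tilde u_{vv\beta}\geq0$. Also $(\ell-\tilde u)_\beta=\langle q-d\tilde u,\beta\rangle>0$, because $q$ is interior to $\tilde Q$. Hence $P_\beta>0$, which proves the claim.

At an interior maximum, Pogorelov's computation (see \cite[Ch.~3]{Fig}) bounds $P$ in terms of $n$ and $\sup\lvert(\tilde u-\ell)_v\rvert$. So $\tilde u_{vv}$ is uniformly bounded near $p$, and the bound passes to $u$.
\end{proof}

The next lemma is where the monodromy is used.

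\begin{lem}\label{lem short}
As $x\to p$ in $B\setminus\Gamma$, we have $\lambda\to0$ and $\lambda/\rho^2\to\infty$.
\end{lem}

\begin{proof}
By lemma \ref{lem pog} and \eqref{eq cometric}, the functions $s$ and $y_i$ have bounded gradient near $p$. So there is $c_1>0$ such that, for $x$ near $p$, the map $(s,y)$ moves by less than $\rho(x)/2$ on the geodesic ball $B_g(x,c_1\rho(x))$. This ball is then relatively compact in $B'_n$ or in $B'_{n+1}$.

We first prove the second assertion. In such a chart, let $y_1=\partial u/\partial x_1$, where $x_1=s$. This function is harmonic, and $\langle\nabla y_1,\nabla s\rangle=1$. It has a limit at $p$ from each of the two facets. The two limits agree, because $y_1$ is continuous across a part of $\{s=0\}$ that accumulates at $p$. So its oscillation on the ball tends to zero. The Cheng-Yau estimate \cite{CY} gives $\lvert\nabla y_1\rvert(x)=o(1/\rho)$. Since $1\le\lambda\lvert\nabla y_1\rvert^2$, we get $\lambda/\rho^2\to\infty$.

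Now let $M=\limsup_{x\to p}\lambda$, which is finite, and assume that $M>0$. Take $x_i\to p$ with $\lambda(x_i)\to M$, and put $\rho_i=\rho(x_i)$. Rescale $g$ by $\rho_i^{-2}$, and choose affine coordinates that are orthonormal at $x_i$. By Calabi's estimate and Schauder theory, the rescaled metrics subconverge smoothly on a ball of fixed radius. The affine functions $(s-s(x_i))/\rho_i$ subconverge to a harmonic function $s_\infty$. It satisfies $\lvert\nabla s_\infty\rvert^2\le M$, with equality at the centre. By the Bochner formula and the strong maximum principle, $\lvert\nabla s_\infty\rvert^2\equiv M$ and $\nabla^2s_\infty=0$. Therefore, for a fixed $c_2>0$,
\begin{equation}\label{eq split}
\lambda\to M\quad\text{and}\quad\rho_i\lvert\nabla^2s\rvert\to0
\end{equation}
uniformly on $B_g(x_i,c_2\rho_i)$.

Where $\lambda\geq M/2$, the matrix $H'$ is bounded above and below. There $g$ is uniformly equivalent to the Euclidean metric in the coordinates $(s,y)$. So \eqref{eq split} holds on a Euclidean ball of radius $c_3\rho_i$, where $c_3>0$ does not depend on the choice of the sequence $(x_i)$. We can now repeat the argument with new centres in that ball. After a bounded number of steps, \eqref{eq split} holds on the whole circle
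$$\{\rho=\rho_i,\ y_l=y_l(x_i)\text{ for }2\le l<n\}.$$

On the half of this circle that lies in $\tau_0$, consider the vector field $W=\nabla s/\lambda$. Let $D$ be the flat connection of $\tau_0$. The Christoffel symbols of $g$ are $\frac12u^{jl}u_{lab}$, which gives $D(\nabla s)=2\nabla(\nabla s)$. Hence $\lvert DW\rvert_g\le C\lvert\nabla^2s\rvert$. As $ds(W)=1$, the derivative $DW$ takes values in $\ker ds$, where $g=H'$ is comparable to a fixed norm. The half circle has length $O(\rho_i)$. So the values of $W$ at its two ends differ by $o(1)$.

These ends lie in $\{s=0\}\cap B_j$, for $j=n$ and $j=n+1$. In $B_j$, the transposition of $\xi_0$ and $\xi_1$ is an affine isometry that fixes $\{s=0\}$. On that hyperplane $W$ is therefore its $(-1)$-eigenvector with $ds(W)=1$. In the coordinates $(\xi_1,\dots,\xi_{n+1})$ of $\tau_0$, this vector is
$$\tfrac12\big(\mathbf 1+e_1-(n+2)e_j\big).$$
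The two values differ by $\frac{n+2}2\partial_n$. This is a contradiction, so $M=0$.
\end{proof}

\section{Wall-crossing}\label{sec wall}

\subsection{The two sides of the wall}
Work in the $j$-th chart, with $j\in\{n,n+1\}$. If $m\in\Lambda$ is not a multiple of $ds$, then $\lvert\langle m,\partial_i\rangle\rvert\geq1$ for some $i$. By lemma \ref{lem pog}, $\lvert m\rvert_g$ is then bounded below near $p$, uniformly in $m$. Lemma \ref{lem short} and \eqref{eq lattice} therefore give
\begin{equation}\label{eq mu}
\mu=k\sqrt\lambda\qquad\text{near }p .
\end{equation}

Choose a small box
$$N=\{\lvert s\rvert<r_0,\ \lvert y-y(p)\rvert<2r\}.$$
We require that on its closure \eqref{eq mu} holds, $H'\le C_0^2\,\mathrm{Id}$, all points of $\Gamma$ satisfy \eqref{gen}, and $\xi_2,\dots,\xi_{n+1}>\gamma$ for some $\gamma>0$. Lemma \ref{lem short} applies at each point of $\Gamma\cap\bar N$. Hence $s^2/\lambda$ extends continuously by zero to all of $\{s=0\}\cap\bar N$. Keeping $r$ fixed, we decrease $r_0$ so that
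\begin{equation}\label{eq r0}
kr_0<\gamma\qquad\text{and}\qquad 4C_0\lvert s\rvert\le r\sqrt\lambda\ \text{ on }N\setminus\Gamma .
\end{equation}
By \eqref{eq vol}, the exponent $\gamma$ works for the $j$-th chart over $D_j=N\cap B_j'$. Note that $D_j$ is obtained from $N$ by removing $\{s=0\}\setminus B_j$. Let $\bar\phi^{\,j}_t$ be the average of $\phi_t$ in the $j$-th chart, and put
$$N'=\{\lvert s\rvert<r_0/3,\ \lvert y-y(p)\rvert<r\}.$$

\begin{prop}\label{prop sides}
Let $x\in N'\cap D_j$. The following estimates hold with all derivatives.
\begin{enumerate}
\item For each $\eta>0$, we have $\phi_t-\bar\phi^{\,j}_t=O(\lvert t\rvert^{k\lvert s(x)\rvert-\eta})$ over a neighbourhood of $x$.
\item If $x\in B_j$, there is $\sigma>0$ such that $\phi_t-\bar\phi^{\,j}_t=O(\lvert t\rvert^{k\lvert s(x)\rvert+\sigma})$ over a neighbourhood of $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\chi=(1-\lvert y-y(x)\rvert^2/r^2)_+$. Then $\lvert\nabla\chi\rvert\le2C_0r^{-1}\sqrt{1-\chi}$.

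In case (1), put $\beta=0$. In case (2) we have $y_n(x)\neq0$, and we put
$$\beta=(1-\lvert y-y(x)\rvert^2/r_1^2)_+,\qquad r_1=\min\{r,\lvert y_n(x)\rvert/2\}.$$
The support of $\beta$ in $\bar N$ is then a compact subset of $B_j$, on which $\lambda$ is bounded below. Also $\lvert\nabla\beta\rvert\le C\sqrt{1-\chi}$. So for small $\sigma>0$ we have $2\sigma\lvert\nabla\beta\rvert\le\frac12\sqrt{\lambda(1-\chi)}$.

Let $a_1=k\lvert s\rvert\chi+2\sigma\beta$. By \eqref{eq cometric} and \eqref{eq r0}, almost everywhere
$$\lvert\nabla a_1\rvert^2=k^2\lambda\chi^2+\big\lvert k\lvert s\rvert\nabla\chi+2\sigma\nabla\beta\big\rvert^2\le k^2\lambda(\chi^2+1-\chi)\le\mu^2 .$$
The function $a=\min\{a_1,\ k(r_0-\lvert s\rvert)\}$ satisfies the same inequality. It is at most $\gamma$, and it tends to zero on the boundary of $D_j$, including the removed half-hyperplane. For $\sigma$ small, its value at $x$ is $k\lvert s(x)\rvert+2\sigma\beta(x)$. We conclude by proposition \ref{prop agmon}.
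\end{proof}

We now compare the two charts over $\tau_0^\circ$. Set $z_0=1$. After rescaling $t$, we may assume that $z_0^{n+2}$ has coefficient $1$ in $F$. We use the $(n+1)$-th chart, whose coordinates are $z_1,\dots,z_n$, and we write $\bar\phi_t=\bar\phi_t^{\,n+1}$. In the $n$-th chart we replace $z_{n+1}$ by the monomial
$$z_n'=-t/(z_1\cdots z_{n-1}z_{n+1}).$$
This does not change the torus action of that chart. The equation of $X_t$ becomes the wall-crossing transformation
\begin{equation}\label{eq wc}
z_n=z_n'\,F(z).
\end{equation}

\begin{prop}\label{prop jump}
Let $x\in N'\cap\tau_0^\circ$ be off the wall. There is $\sigma>0$ such that over a neighbourhood of $x$, up to $O(\lvert t\rvert^{ks(x)+\sigma})$ with all derivatives,
$$\phi_t-\bar\phi_t=\begin{cases}0&\text{if }x\in B_{n+1},\\ \eps\,\partial_n\bar\phi_t^{\,n}\cdot\re(cz_1^k)&\text{if }x\in B_n .\end{cases}$$
Here $\bar\phi^{\,n}_t$ is regarded as a function on the base. It converges to $u$ with all derivatives.
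\end{prop}

\begin{proof}
The first case is proposition \ref{prop sides}(2). In the second case, \eqref{eq wc} shows that a point lying over $x'$ in the $(n+1)$-th chart lies over $x'+\eps\log\lvert F\rvert\,\partial_n$ in the $n$-th chart. Proposition \ref{prop sides}(2) for $j=n$ gives
$$\phi_t=\bar\phi_t^{\,n}\big(x'+\eps\log\lvert F\rvert\,\partial_n\big)+O(\lvert t\rvert^{ks(x)+\sigma}).$$
The monomials of $F$ that involve one of $z_2,\dots,z_{n+1}$ are $O(\lvert t\rvert^\gamma)$, and $0<ks(x)<\gamma$. After shrinking $\sigma$ and the neighbourhood, we thus have $\log F=cz_1^k+O(\lvert t\rvert^{ks(x)+\sigma})$, and $(\log F)^2$ is absorbed in the error. Expand $\bar\phi^{\,n}_t$ to first order and subtract the average.
\end{proof}

\subsection{The obstruction}
We now show that a holomorphic change of coordinates cannot remove this jump.

\begin{prop}\label{prop obstruction}
Let $x^*\in N'\cap\tau_0^\circ$ be on the wall, put $s^*=s(x^*)$, and let $U$ be a ball around $x^*$. Along a sequence $t\to0$, let $V_t$ be uniformly bounded holomorphic vector fields on $T_t(U)$. Assume that their constant terms $v_t$ converge to some $v\in\C^n$ with $ds(v)\ne0$. Then
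$$\liminf\ \frac{\sup_{T_t(U)}\lvert\Lie_{V_t+\bar V_t}\omega_t\rvert}{R\,\lvert t\rvert^{ks^*}}>0 .$$
\end{prop}

\begin{proof}
Assume that the ratio tends to zero along a subsequence. Write
$$V_t=v_t+V',\qquad V'=\sum_{m'\neq0}b_{m'}z^{m'},\quad b_{m'}\in\C^n .$$
Over a smaller ball around $x^*$ we have $V'=O(\lvert t\rvert^\kappa)$ with all derivatives. In that ball choose points $x^+\in B_{n+1}\cap N'$ and $x^-\in B_n\cap N'$ with $s(x^\pm)=s^*$. All the computations below take place within distance $O(\eps)$ of these two points.

Put $m=k\,ds$, so that $z^m=z_1^k$ has size comparable to $\lvert t\rvert^{ks^*}$. Write the $m$-th Fourier component of $\phi_t$ as $z^mh(x)$. By proposition \ref{prop jump} there is $\sigma>0$ such that, with all derivatives,
\begin{equation}\label{eq h}
h=O(\lvert t\rvert^\sigma)\ \text{ near }x^+,\qquad h=\tfrac{\eps c}2\,\partial_n\bar\phi^{\,n}_t+O(\lvert t\rvert^\sigma)\ \text{ near }x^- .
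\end{equation}

We have $\Lie_{V_t+\bar V_t}\omega_t=i\ddbar\big((V_t+\bar V_t)\phi_t\big)$. By proposition \ref{prop sides}(1), the term $(V'+\bar V')(\phi_t-\bar\phi_t)$ is $O(\lvert t\rvert^{ks^*+\kappa/2})$ with all derivatives. The $m$-th Fourier component of the remaining terms of $(V_t+\bar V_t)\phi_t$ is $z^m(\Phi_0+\Phi_1)$, where
$$\Phi_0=-R\langle m,v_t\rangle h+dh(\re v_t),\qquad\Phi_1=\tfrac12\,d\bar\phi_t(\alpha)+\tfrac12\,E\;d\bar\phi_t(\alpha').$$
Here
$$\alpha=b_m,\qquad\alpha'=\lvert t\rvert^{-2ks^*}\,\overline{b_{-m}},\qquad E(x)=e^{2Rk(s(x)-s^*)} .$$
For any function $\Phi(x)$,
$$4\,\partial_{\zeta_j}\partial_{\bar\zeta_l}(z^m\Phi)=Rz^m\,\mathcal D(\Phi)_{jl},\qquad\text{where }\ \mathcal D(\Phi)=\eps D^2\Phi-2\,m\otimes d\Phi .$$
Taking Fourier components commutes with $\ddbar$. So our assumption gives
\begin{equation}\label{eq small}
\mathcal D(\Phi_0)+\mathcal D(\Phi_1)=o(1).
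\end{equation}
Let $H^\pm=D^2u(x^\pm)$. Since $dE=2RE\,m$, near $x^\pm$ we have
\begin{equation}\label{eq gauge}
\mathcal D(\Phi_1)=-m\otimes H^\pm\alpha+E\,(H^\pm\alpha')\otimes m+o(\lvert\alpha\rvert+\lvert\alpha'\rvert).
\end{equation}

Near $x^+$, \eqref{eq h} gives $\mathcal D(\Phi_0)=o(1)$. Evaluate \eqref{eq small} at $x^+$, where $E=1$, and at $x^++\eps\,\partial/\partial x_1$, where $E=e^{2k}$. By \eqref{eq gauge}, both $(H^+\alpha')\otimes m$ and $m\otimes H^+\alpha$ are then $o(1+\lvert\alpha\rvert+\lvert\alpha'\rvert)$. Hence $\alpha\to0$ and $\alpha'\to0$.

It follows that $\mathcal D(\Phi_1)(x^-)\to0$. On the other hand, \eqref{eq h} gives
$$\mathcal D(\Phi_0)(x^-)\longrightarrow c\,\langle m,v\rangle\;m\otimes H^-\partial_n\neq0 .$$
This contradicts \eqref{eq small}.
\end{proof}

\begin{proof}[Proof of theorem C]
On $\tau_0$ we have $s=\xi_1$. Assertion (3) is proposition \ref{prop jump}.

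By \eqref{eq wc}, the generators of the torus actions of the two charts differ by $o(1)$ over compact subsets of $\tau_0^\circ$. So both forms $i\ddbar\bar\phi^{\,j}_t$ are semi-flat there. Proposition \ref{prop sides} therefore gives (2) and the upper bound in (1).

Suppose that the lower bound in (1) fails along a sequence $t\to0$. By \eqref{eq Lie dev}, over a ball around $x$ there are vector fields $V_1,\dots,V_n$ as in definition \ref{def dev} with $\Lie_{V_j+\bar V_j}\omega_t=O(\lvert t\rvert^{k\xi_1(x)})$. Along a subsequence, their constant terms converge to a basis of $\C^n$. One vector of this basis is not killed by $ds$, which contradicts proposition \ref{prop obstruction}.
\end{proof}

\section{Corrections away from the walls}\label{sec prop}

\subsection{Continuation of approximate symmetries}
Fix a sequence $t\to0$. We call a quantity \emph{negligible} if it is $O(\lvert t\rvert^A)$ for every $A$ along this sequence. We use the following form of the two-constants theorem. Suppose that uniformly bounded holomorphic functions on a domain of $\C^N$ are negligible on a fixed non-empty open subset, either of the domain or of a maximal totally real affine subspace. Then they are negligible on every compact subset.

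Consider any collapsing chart over a connected open set $D$, and let $v\in\C^n$. We say that $v$ is a \emph{symmetry at} $x\in D$ if, over some ball around $x$, there are uniformly bounded holomorphic vector fields $V_t$ whose constant terms tend to $v$ and for which $\Lie_{V_t+\bar V_t}\omega_t$ is negligible.

\begin{prop}\label{prop continuation}
If $v$ is a symmetry at one point of $D$, it is a symmetry at every point of $D$.
\end{prop}

\begin{proof}
Let $K\subset D$ be compact, and lift everything to $\C^n$. The $\phi_t$ satisfy uniform $\mathcal C^r$-bounds and solve a uniformly elliptic equation whose data are uniformly real-analytic. By analytic regularity \cite{Mo}, there is $r>0$ with the following property. For each $x_0\in K\subset\C^n$, let $\mathbb B$ be the ball of radius $r$ about $x_0$ in $\C^n$. Then $\phi_t(\zeta)=\Psi_t(\zeta,\bar\zeta)$, where the $\Psi_t(\zeta,\zeta')$ are holomorphic and uniformly bounded near $\bar{\mathbb B}\times\bar{\mathbb B}$. After decreasing $r$, the matrices $(\partial_{\zeta_j}\partial_{\zeta'_l}\Psi_t)$ have uniformly bounded inverses there.

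Since $D$ is connected, it suffices to show that a symmetry at $x_0\in K$ is a symmetry at every point within distance $r/2$ of $x_0$. Let $V=V_t$ be the given fields near $x_0$, and put $V^*(\zeta')=\overline{V(\bar\zeta')}$. Define
$$S_V(\zeta,\zeta')=V(\zeta)\cdot\partial_\zeta\Psi_t+V^*(\zeta')\cdot\partial_{\zeta'}\Psi_t .$$
The restriction of $\partial_\zeta\partial_{\zeta'}S_V$ to $\{\zeta'=\bar\zeta\}$ is the matrix of $\Lie_{V+\bar V}\omega_t$. So $\partial_\zeta\partial_{\zeta'}S_V$ is negligible near $(x_0,x_0)$. Hence, for $\zeta$ near $x_0$,
$$\partial_{\zeta'}S_V(\zeta,x_0)-\partial_{\zeta'}S_V(x_0,x_0)$$
is negligible. Define a vector field $\tilde V$ by the linear system
$$\sum_j\tilde V^j(\zeta)\,\partial_{\zeta_j}\partial_{\zeta'_l}\Psi_t(\zeta,x_0)=\partial_{\zeta'_l}S_V(x_0,x_0)-\partial_{\zeta'_l}\big(V^*\cdot\partial_{\zeta'}\Psi_t\big)(\zeta,x_0).$$
The right-hand side involves only the $1$-jet of $V$ at $x_0$. So $\tilde V$ is holomorphic and uniformly bounded on all of $\mathbb B$, and $\tilde V-V$ is negligible near $x_0$.

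The functions $\partial_\zeta\partial_{\zeta'}S_{\tilde V}$ and $\tilde V(\zeta+2\pi i\eps e_j)-\tilde V(\zeta)$ are holomorphic, locally uniformly bounded, and negligible near the centre. They are therefore negligible on compact subsets. Thus $\tilde V$ preserves $\omega_t$ and is periodic, both up to negligible errors.

It remains to make $\tilde V$ exactly periodic. Choose $\chi\in\mathcal C_c^\infty(\R^n)$ whose translates under $\Z^n$ sum to $1$. Over the ball of radius $3r/4$, put
$$V^\sharp(\zeta)=\sum_{e\in\Z^n}\chi\Big(\frac{\theta}{2\pi\eps}+e\Big)\,\tilde V(\zeta+2\pi i\eps e).$$
This field is periodic. On a fundamental domain, $V^\sharp-\tilde V$ is negligible with all derivatives, so the same is true of $\bar\partial V^\sharp$ on the tube. The tube over a ball is Stein, and $\lvert x\rvert^2$ is a bounded, uniformly strictly plurisubharmonic weight on it. By H\"ormander's theorem and interior estimates, we can make $V^\sharp$ holomorphic by a correction that is negligible with all derivatives over the ball of radius $2r/3$. The corrected fields are uniformly bounded there. Their Lie derivatives of $\omega_t$ are negligible, and their constant terms tend to $v$.
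\end{proof}

\subsection{Proof of theorem B}
The upper bound follows from theorem \ref{thm known}(1) and proposition \ref{prop agmon}, applied to a small multiple of a cut-off function that is positive on $\bar U$.

For the lower bounds, note that $U$ contains a smaller ball that is relatively compact in an open facet, say $\tau_0^\circ$. Suppose that one of the two lower bounds fails for every $A$. Using \eqref{eq Lie dev} in the case of $\dev_t$, we find a sequence $t\to0$ and uniformly bounded holomorphic vector fields over this ball with negligible Lie derivative of $\omega_t$. These fields are bounded away from zero. So along a subsequence their constant terms tend to some $v\ne0$, which is a symmetry at a point of $\tau_0^\circ$.

By proposition \ref{prop continuation}, $v$ is a symmetry at every point of $\tau_0^\circ$. This property does not depend on which chart is used over the facet. Since $v\neq0$, we have $d\xi_i(v)\ne0$ for some $i\geq1$. Our hypotheses on $F$ are invariant under permutations, so we may assume that $i=1$. Choose $p$ as in \eqref{gen} and a point $x^*\in N'\cap\tau_0^\circ$ on its wall. Then $v$ is a symmetry at $x^*$ with $ds(v)\neq0$. This contradicts proposition \ref{prop obstruction}. \qed

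\end{document}
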